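# Moduli spaces of hypersurfaces in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli space of surfaces of degree $d$ in $\mathbb P^3$ is rational over every field of characteristic $p>0$ once $d$ exceeds an absolute constant; if $p\le d-2$, it is enough that $d\ge10$. For hypersurfaces of large degree $d$ in $\mathbb P^{n-1}$, we show that the moduli space is birational to the product of a projective space and a variety depending only on $n$ and $\gcd(n,d)$. If $\gcd(n,d)$ is a power of $p$, the moduli space has a purely inseparable parametrization.

## 1. Introduction

### 1.1. Moduli of hypersurfaces

Let $k$ be a field, $E=k^n$, and $G=\mathrm{PGL}_n$, and let $R_d=\operatorname{Sym}^dE^*$ be the space of forms of degree $d$. Recall that the *moduli space* $M_{n,d}$ of hypersurfaces of degree $d$ in $\mathbb P^{n-1}$ is, birationally, the variety with function field $k(\mathbb P(R_d))^G$. A classical problem of invariant theory asks whether it is rational.

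Over $\mathbb C$, the answer is affirmative for $n=2$, see F. Bogomolov, P. Katsylo [BK]. For $n=3$ it is affirmative in all but finitely many degrees, by the work of N. Shepherd-Barron [SB], Katsylo [K], and C. Böhning, H.-C. Graf von Bothmer, and J. Kröker [BB], [BBK]. I am not aware of a published rationality theorem for $n\ge4$, $d\ge4$.

The difficulty of the problem depends on the number
$$g=\gcd(n,d).$$
If $g=1$, then $M_{n,d}$ is easily seen to be stably rational. If $g>1$, the generic hypersurface lies in a nontrivial Severi–Brauer variety, so it has no distinguished point or hyperplane to project from. In the extreme case $g=n$, the function field is stably isomorphic to the centre $Z_n$ of the generic division algebra, that is, the field of conjugation invariants of a pair of $n\times n$ matrices. E. Formanek [F] proved that $Z_4$ is rational over any field. Over $\mathbb C$, the field $Z_n$ is stably rational for $n\mid420$, see C. Bessenrodt, L. Le Bruyn [BL].

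### 1.2. Principal results

From now on, $n\ge4$ and $k$ is an arbitrary field of characteristic $p>0$. Birational maps are defined over $k$.

**Theorem 1.2.1.** *There is an absolute constant $d_0$ such that the moduli space $M_{4,d}$ of surfaces of degree $d$ in $\mathbb P^3$ is rational over $k$ for all $d\ge d_0$. It is also rational whenever $d\ge10$ and $p\le d-2$.*

In particular, all degrees $d\ge10$ are covered in characteristics $2$, $3$, $5$, and $7$.

For a divisor $g$ of $n$, put
$$A_{n,g}=(\Lambda^gE)^{\oplus2n^2}\quad(g<n),\qquad A_{n,n}=k\oplus\operatorname{End}E\oplus\operatorname{End}E,$$
and let $Y_{n,g}$ be a variety with function field $k(\mathbb P(A_{n,g}))^G$. Thus, $k(Y_{n,n})=Z_n$.

**Theorem 1.2.2.** *For each $n$, there is a constant $d_0(n)$, independent of $k$ and $p$, such that $M_{n,d}$ is birational to the product of $Y_{n,g}$ and a projective space for all $d\ge d_0(n)$.*

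Hence, in large degree, stable rationality of $Y_{n,g}$ is the only obstruction to the rationality of $M_{n,d}$. If $g=n$ and $p$ is not too large, the degree need not be large compared with $n$. The next statement includes the Calabi–Yau case $d=n$.

**Theorem 1.2.3.** *If $n\ge17$, $n\mid d$, and $p\le d-2$, then $k(M_{n,d})$ is a purely transcendental extension of $Z_n$.*

Theorems 1.2.2 and 1.2.3 are proved in Section 5.1, and Theorem 1.2.1 in Section 5.2.

**Remark.** We do not estimate $d_0$, and the surfaces of degree $d<d_0$ not covered by the second part of Theorem 1.2.1 are left open. Nor do we decide whether $Y_{n,g}$ is stably rational in general.

### 1.3. Digression: inseparable parametrizations

When $g$ is a power of $p$, the Frobenius morphism gives an unconditional statement in every dimension. It is proved in Section 5.3.

**Theorem 1.3.1.** *Assume that $g$ is a power of $p$, and that either $d$ is sufficiently large in terms of $n$ or the hypotheses of Theorem 1.2.3 hold. Then $k(M_{n,d})$ has a finite purely inseparable extension that is rational over $k$.*

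### 1.4. Contents of the paper

In §2, we reduce the problem to splitting off a large projective space from $\mathbb P(R_d)$ equivariantly. In §3, this is done for $p$ sufficiently smaller than $d$, using submodules of $R_d$ generated by $p$-th powers.

For $p>d$ the module $R_d$ is irreducible, and for $p$ just below $d$ these submodules are too small. Both cases are treated in §4 by the double bundle method of [BK]. As in the work [K], [BBK] on plane curves of degree divisible by three, we pair $R_d$ with forms of a lower degree. The method requires an exact coincidence of dimensions and a nondegeneracy statement, and we establish both for all large $d$. (The argument of §4 works in characteristic zero as well.)

In §5, we deduce the theorems stated above.

## 2. The reduction

### 2.1. Statements

A *module* is a finite dimensional algebraic representation $A$ of $\mathrm{GL}_n$ over $k$ on which the scalars $t$ act by a single character $t^w$. We call $w$ the *weight* of $A$ and $\gcd(n,w)$ its *index*.

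A module $A$ is *free* if the scheme-theoretic stabilizer in $G$ of a general point of $\mathbb P(A)$ is trivial. In this case, a dense open subset of $\mathbb P(A)$ is a $G$-torsor over a variety $X_A$ with function field $k(\mathbb P(A))^G$, see [BF, Theorem 4.7].

We write $\approx$ for $G$-equivariant birational equivalence. The action on a space denoted by $\mathbb P^s$ is always trivial. We say that $R_d$ has a *reduction of level $s$* if
$$\mathbb P(R_d)\approx\mathbb P(A)\times\mathbb P^s$$
for some free module $A$ of index $g=\gcd(n,d)$.

**Theorem 2.1.1.** *Given $n$ and $\ell\ge1$, there is a constant $d_1(n,\ell)$, independent of $k$, such that $R_d$ has a reduction of level at least $\ell$ for all $d\ge d_1(n,\ell)$.*

**Theorem 2.1.2.** *Let $p\le d-2$.*

1. *If $n=4$ and $d\ge10$, then $R_d$ has a reduction of level at least $32$.*
2. *If $n\ge17$ and $d\ge17$, then $R_d$ has a reduction of level at least $2n^2$.*

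Theorem 2.1.2 is proved in Section 3.2, and Theorem 2.1.1 in Sections 3.3 and 4.5.

### 2.2. The no-name lemma

The following lemma is standard.

**Lemma 2.2.1.** *Let $A$ be a free module, and let $\mathcal E$ be a $\mathrm{GL}_n$-equivariant vector bundle of rank $r$ on a dense open invariant subset of $\mathbb P(A)$. Assume that the scalars act on $\mathcal E$ with a weight divisible by the index of $A$. Then $\mathbb P(\mathcal E)\approx\mathbb P(A)\times\mathbb P^{r-1}$.*

*Proof.* The bundle $\mathcal O(-1)$ has the same weight as $A$, and the character $\det$ has weight $n$. Twisting by their powers, we may assume that $\mathcal E$ has weight zero. Then it is $G$-equivariant, and over a dense open subset it descends to $X_A$, where it is generically trivial. ∎

**Corollary 2.2.2.** *If $K\subset R_d$ is a submodule and $A=R_d/K$ is free, then $R_d$ has a reduction of level $\dim K$.*

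*Proof.* The blow-up of $\mathbb P(R_d)$ along $\mathbb P(K)$ is $\mathbb P(\mathcal E)$, where $\mathcal E\subset R_d\otimes\mathcal O_{\mathbb P(A)}$ is the preimage of $\mathcal O(-1)$. ∎

**Corollary 2.2.3.** *Let $A_0$ be a free module of index $g$. If $R_d$ has a reduction of level $s\ge\dim A_0-1$, then $M_{n,d}$ is birational to $X_{A_0}\times\mathbb P^N$, where $N=\dim R_d-\dim A_0$.*

*Proof.* Applying Lemma 2.2.1 to both projections of $\mathbb P(A)\times\mathbb P(A_0)$, we obtain
$$\mathbb P(R_d)\approx\mathbb P(A)\times\mathbb P(A_0)\times\mathbb P^{s-\dim A_0+1}\approx\mathbb P(A_0)\times\mathbb P^N.$$
It remains to take invariants. ∎

### 2.3. A freeness criterion

Let $\rho(A)$ be the rank of the operator by which the root element $e_{12}\in\mathfrak{gl}_n$ acts on $A$. All root elements are conjugate, so any of them can be used. The next lemma is a dimension count of a familiar kind, *cf.* [GG].

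**Lemma 2.3.1.** *If $\rho(A)>2(n^2-1)$, then $A$ is free.*

*Proof.* We may assume $k$ algebraically closed. Suppose that a non-scalar $X\in\mathfrak{gl}_n$ has an eigenspace of codimension $c$ in $A$, with eigenvalue $\lambda$. After conjugation, $X_{12}\ne0$. Let $X_t$ be the conjugate of $X$ by $\operatorname{diag}(t^{-1},t,1,\dots,1)$. For $t\ne0$, the operator $t^2(X_t-\lambda)$ has rank $c$ on $A$, and at $t=0$ it specializes to $X_{12}e_{12}$. Hence $c\ge\rho(A)$.

Now suppose that a non-scalar $\gamma\in\mathrm{GL}_n$ has an eigenspace of codimension $c$, with eigenvalue $\lambda$. Choose a matrix $X$ of rank one that does not commute with $\gamma$. The matrix $X'=\gamma X\gamma^{-1}-X$ has rank one or two, so it is not scalar. On $A$, it acts as $[\gamma-\lambda,X]\gamma^{-1}$, which has rank at most $2c$. By the previous paragraph, $2c\ge\rho(A)$.

In both cases, $c>n^2-1=\dim G$. Therefore, the points of $\mathbb P(A)$ fixed by a nontrivial element of $G$, or by a nonzero element of its Lie algebra, lie in a proper closed subset. All other points have trivial scheme-theoretic stabilizer. ∎

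## 3. The Frobenius filtration

Throughout the rest of the paper,
$$m=n-1,\qquad b(x)=\binom{x+m}{m},$$
so that $\dim R_x=b(x)$. In this section, $d=jp+r$ with $j\ge1$ and $0\le r<p$.

### 3.1. The submodules $K_t$

For a monomial $x^\gamma\in R_d$, let $c_i\in[0,p-1]$ be the residue of $\gamma_i$ modulo $p$, and put $\sigma(\gamma)=\sum c_i$. Clearly, $\sigma(\gamma)\equiv d\pmod p$.

For $0\le t\le d-p$ with $t\equiv d\pmod p$, let $K_t\subset R_d$ be the span of the monomials with $\sigma\le t$. Equivalently, $K_t$ is spanned by the products $f^pf'$ with $f\in R_{(d-t)/p}$ and $f'\in R_t$. Hence it is a submodule. (All submodules of $R_d$ are described by S. Doty [D].) Counting monomials, we get
$$\dim K_r=b(j)\,b(r),\qquad\dim K_t\ge b(t).\tag{3.1}$$

Let $\mu(t)$ be the number of integral quadruples $(c_1,\dots,c_4)$ with sum $t$ such that
$$0\le c_1\le p-2,\qquad1\le c_2\le p-1,\qquad0\le c_3,c_4\le p-1.$$

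**Lemma 3.1.1.** *One has*
$$\rho(R_d/K_t)\ge\mu(t+p)\;b\Bigl(\frac{d-t}p-1\Bigr).$$
*If $n\ge8$, $d\ge5$, and $t\le p$, then also $\rho(R_d/K_t)\ge\binom{n-4}4$.*

*Proof.* The monomials with $\sigma\ge t+p$ form a basis of $R_d/K_t$. Those with $c_1\le p-2$ and $c_2\ge1$ are sent by the root element $x_1\partial/\partial x_2$ to nonzero multiples of distinct monomials with the same $\sigma$. Thus, it suffices to count such monomials.

For the first bound, multiply $x_1^{c_1}\cdots x_4^{c_4}$, where $\sum c_i=t+p$, by $p$-th powers of monomials.

For the second bound, fix $\alpha,\beta\ge0$ with $\alpha+\beta=d-5$ whose residues have sum at least $t+p-5$. This is possible since $t+p-5\le\min(2p-2,\,d-5)$ and $t\equiv d\pmod p$. Multiply $x_2x_3^\alpha x_4^\beta$ by the squarefree monomials of degree four in $x_5,\dots,x_n$. ∎

**Lemma 3.1.2.** *For $0\le r<p$, one has $\mu(p+r)\ge p^2-p-1$ and $\mu(2p+r)\ge p-r-2$. If $p\ge5$, then $\mu(2p)\ge32$.*

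*Proof.* The number of admissible pairs $(c_1,c_2)$ with sum $u$ is $u$ for $1\le u\le p-1$, and $p-2$ for $u=p$. The number of pairs $(c_3,c_4)$ with sum $z\in[0,2p-2]$ is $\min(z+1,\,2p-1-z)$.

For the total $p+r$, each of the $p(p-1)/2$ pairs with $u\le p-1$ has at least two completions, except that the pair with $u=1$ may have only one. For the total $2p+r$, each $u\in[r+2,p-1]$ contributes $u(u-r-1)\ge1$.

For the total $2p$, the values $u=2,\dots,6$ contribute $70$ if $p\ge7$. If $p=5$, the values $u=2,\dots,5$ contribute $2+6+12+12=32$. ∎

### 3.2. Proof of Theorem 2.1.2

By Corollary 2.2.2 and Lemma 2.3.1, we need a submodule $K$ of the stated dimension with $\rho(R_d/K)>2(n^2-1)$. The assumption $p\le d-2$ excludes $(j,r)=(1,0)$ and $(1,1)$.

(1) Here $b(0),\dots,b(5)$ are $1,4,10,20,35,56$, and we need $\rho\ge31$. If $d=2p$ or $d=3p$, then $p\ge5$, and $K=K_p$ has $\dim K\ge56$ and $\rho\ge32$.

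Otherwise, take $K=K_r$. By (3.1), $\dim K\ge35$, and by the two lemmas $\rho\ge(p^2-p-1)\,b(j-1)$. Since $d\ge10$, one has $j\ge5,3,2$ for $p=2,3,5$, which gives $\rho\ge35,50,76$, respectively. For $p\ge7$, one has $\rho\ge41$.

(2) If $d=2p$, take $K=K_p$. Otherwise, $j+r\ge3$, and we take $K=K_r$. In both cases, $\dim K\ge b(3)\ge2n^2$ and $\rho\ge\binom{n-4}4\ge2n^2$, as $n\ge17$. ∎

### 3.3. Proof of Theorem 2.1.1: the case $p\le d-\ell$

If $j\ge\ell$ or $r\ge\ell$, then $\dim K_r\ge\ell$ and
$$\rho(R_d/K_r)\ge(p^2-p-1)\,j\ge jp/2>d/4.$$
Otherwise, $2\le j<\ell$ and $r<\ell$, so that $p>(d-\ell)/\ell$. In this case,
$$\dim K_{r+p}>p,\qquad\rho(R_d/K_{r+p})\ge p-\ell-2.$$
In either case, Lemma 2.3.1 and Corollary 2.2.2 give the required reduction once $d$ is large in terms of $n$ and $\ell$. ∎

## 4. Differential operators

Let $S_i=\operatorname{Sym}^iE$ be the space of forms of degree $i$ in the dual variables $y_1,\dots,y_n$. The substitution $y_i\mapsto\partial/\partial x_i$ defines an equivariant map
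$$\iota\colon S_d\to R_d^*.$$
Its kernel $K$ is spanned by the monomials having an exponent at least $p$. Put $\kappa=\dim K$. Thus, $\kappa=0$ if $p>d$, and $\kappa\le n\,b(d-p)$ otherwise.

In Sections 4.1–4.3, we fix positive integers $a$, $e$, $h$ such that
$$d=a+e,\qquad h\le a<p,\qquad n+e+2h<p.\tag{4.1}$$

### 4.1. The modules $H_i$

Regard $B_i=S_{e+i}\otimes R_i$, $0\le i\le h$, as a space of bihomogeneous polynomials in $y$ and $x$. Put
$$q=\sum x_iy_i,\qquad\Omega=\sum\frac{\partial^2}{\partial x_i\,\partial y_i},\qquad H_i=B_i\cap\ker\Omega.$$
For $\varphi\in H_i$, one has
$$\Omega(q^l\varphi)=l\,(n+e+2i+l-1)\,q^{l-1}\varphi.$$
By (4.1), the coefficient is nonzero for $1\le l\le h-i$. It follows by induction on $i$ that $\Omega\circ q$ is invertible on $B_{i-1}$ and $B_i=H_i\oplus qB_{i-1}$. Hence,
$$B_h=\bigoplus_{i=0}^hq^{h-i}H_i,\qquad\dim H_i=\delta(i):=P(i)-P(i-1),\tag{4.2}$$
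where $P(x)=b(e+x)\,b(x)$. Note that $P(-1)=0$.

An element $\varphi(y,x)\in B_h$ defines an operator $\varphi(y,\partial/\partial y)\colon S_a\to S_d$, in which the derivatives act first. This operator sends the power $\xi^a$ of a linear form $\xi=\sum\xi_iy_i$ to
$$a(a-1)\cdots(a-h+1)\;\xi^{a-h}\,\varphi(y,\xi_1,\dots,\xi_n).$$
Since $h\le a<p$, letting $\xi$ vary over $\bar k$ shows that $B_h$ embeds equivariantly in $\operatorname{Hom}(S_a,S_d)$. By Euler's formula, the summand $W_0=q^hH_0$ consists of the operators of multiplication by elements of $S_e$.

### 4.2. The kernel of an operator

**Lemma 4.2.1.** *For any nonzero $D\in B_h\otimes\bar k$, one has $\dim\ker D\le h(a+1)^{m-1}$.*

*Proof.* Write $D(y^\gamma)=\sum_\beta\phi_\beta(\gamma)\,y^{\gamma+\beta}$, where $\beta\in\mathbb Z^n$ and the $\phi_\beta$ are polynomials of degree at most $h$. Take the lexicographically largest $\beta$ for which $\phi_\beta$ does not vanish at all exponents $\gamma$ of degree $a$.

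The forms $D(y^\gamma)$ with $\phi_\beta(\gamma)\ne0$ have distinct leading monomials. Hence, $\dim\ker D$ is at most the number of exponents at which $\phi_\beta$ vanishes. After eliminating $\gamma_n$, these exponents are zeros of a nonzero polynomial of degree at most $h$ on the grid $\{0,\dots,a\}^m$. The grid embeds in $\bar k^m$ because $a<p$. By the Schwartz–Zippel lemma, there are at most $h(a+1)^{m-1}$ such zeros. ∎

### 4.3. The incidence variety

**Proposition 4.3.1.** *In addition to (4.1), assume that $n\mid e$, $a\ge2n^2$, and*
$$b(e)\ge2\kappa+h(a+1)^{m-1}.\tag{4.3}$$
*Assume also that there is a subset $I\subset\{0,\dots,h\}$ such that*
$$0\in I,\qquad\sum_{i\in I}\delta(i)=b(a)-1.\tag{4.4}$$
*Then $R_d$ has a reduction of level $s=b(d)-b(a)$.*

*Proof.* Let $W=\bigoplus_{i\in I}q^{h-i}H_i$. This module contains $W_0$ and has dimension $b(a)-1$. Consider the $G$-invariant subscheme
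$$Z=\bigl\{([F],[u])\in\mathbb P(R_d)\times\mathbb P(S_a)\bigm|\iota(Du)(F)=0\text{ for all }D\in W\bigr\}.$$
It is cut out by $b(a)-1$ bilinear equations, so each of its components has dimension at least $b(d)-1$. We show that $Z$ is geometrically irreducible. All dimensions are computed over $\bar k$.

Let
$$\Gamma=\bigl\{([D],[u])\in\mathbb P(W)\times\mathbb P(S_a)\bigm|Du\in K\bigr\},$$
and let $\Gamma'\subset\mathbb P(W)$ be its projection, which is closed. A point of $\Gamma'\cap\mathbb P(W_0)$ is a form that divides a nonzero element of $K$. Such an element has only finitely many divisors up to scalars, so
$$\dim\bigl(\Gamma'\cap\mathbb P(W_0)\bigr)\le\kappa-1,$$
where the empty set has dimension $-1$. The projective dimension theorem then gives
$$\dim\Gamma'\le\dim W-b(e)+\kappa-1.$$
By Lemma 4.2.1, the fibres of $\Gamma\to\Gamma'$ have dimension at most $\kappa+h(a+1)^{m-1}-1$. Using (4.3), we obtain
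$$\dim\Gamma\le\dim W-2=b(a)-3.\tag{4.5}$$

Let $U_\nu\subset\mathbb P(S_a)$ be the locus where the space $\{D\in W\mid Du\in K\}$ has dimension $\nu$. The fibres of $Z$ over $U_\nu$ are projective spaces of dimension $s+\nu$. For $\nu\ge1$, the bound (4.5) gives $\dim U_\nu\le b(a)-2-\nu$. Therefore, the part of $Z$ over $U_\nu$ has dimension at most $b(d)-2$, and it contains the generic point of no component.

It follows that $U_0$ is nonempty and that the part of $Z$ over $U_0$ is dense in $Z$. This part is $\mathbb P(\mathcal E)$ for an equivariant subbundle $\mathcal E\subset R_d\otimes\mathcal O_{U_0}$ of rank $s+1$. In particular, $Z$ is geometrically irreducible of dimension $b(d)-1$.

Now consider the other projection. The fibre of $Z$ over $[F]$ is the projectivized kernel of a linear map $S_a\to W^*$. It is nonempty because $\dim W<b(a)$. Since $\dim Z=\dim\mathbb P(R_d)$, the kernel is one-dimensional for general $F$. Over the open set where this holds, the linear map is surjective, and the projection is an isomorphism of schemes. Thus, $\mathbb P(R_d)\approx\mathbb P(\mathcal E)$.

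Finally, $S_a$ has index $\gcd(n,a)=g$. Applying $y_1\partial/\partial y_2$ to the monomials $y_2^iy_3^{a-i}$, $1\le i\le a$, we see that $\rho(S_a)\ge a$, so $S_a$ is free. Lemma 2.2.1 gives $\mathbb P(\mathcal E)\approx\mathbb P(S_a)\times\mathbb P^s$. ∎

### 4.4. Sums of dimensions

Condition (4.3) forces $e$ to be large, which leaves few summands for (4.4). The next lemma shows that there are still enough of them. The use of finite differences goes back to Prouhet; for the values of a fixed polynomial, see R. Graham [G].

Here, $f\asymp f'$ means that $f/f'$ lies between two positive constants depending only on $n$.

**Lemma 4.4.1.** *For all sufficiently large $d$, there are integers $e$, $h$ and a subset $I\subset\{0,\dots,h\}$ satisfying (4.4) with $a=d-e$, such that*
$$n\mid e,\qquad e\asymp\tau^{2m+1},\qquad h\asymp\tau^2,\qquad\text{where }\tau=\lfloor d^{1/(2m+3)}\rfloor.$$

*Proof.* Put
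$$Q=\binom{2m}m2^{(m-1)(2m-1)},\qquad c=m!\,Q,\qquad h=2^{2m+1}c\,\tau^2,\qquad e=Cnc\,\tau^{2m+1},$$
where the positive integer $C$, depending only on $n$, is chosen below. Let $\Lambda=2m^2+3m-2$, so that $d^m\asymp\tau^{\Lambda+2}$.

The polynomial $m!\,b(x)$ has integral coefficients. Hence $b$ and $\delta$ are periodic modulo $Q$ with period $c$. Since $b(0)=1$ and $b(-1)=0$, we have
$$\delta(i)\equiv1\pmod Q\quad\text{whenever }c\mid i.\tag{4.6}$$
For $x\in[h/2-1,h]$, all terms in the Leibniz formula for a derivative of $P$ are nonnegative. As $h=o(e)$, we find
$$P'(x)\asymp e^mh^{m-1},\qquad P^{(l)}(x)\asymp e^{2m-l}\quad(m\le l\le2m),\tag{4.7}$$
with constants independent of $C$. Moreover, $P^{(2m)}=\binom{2m}m$.

By the first estimate, the sum of $\delta$ over any $h/(4c)$ integers in $[h/2,h]$ is at least a constant times $C^m\tau^{\Lambda+2}$. Fix $C$ so that this sum exceeds $b(d)$ for large $d$. Then $\delta(i)\asymp\tau^\Lambda$ on $[h/2,h]$.

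*Switches.* A *switch* of shape $(t_1,\dots,t_r)$ is a set of $2^r$ distinct integers
$$i+\sum_{l\in J}t_l,\qquad J\subset\{1,\dots,r\},$$
contained in $[h/2,h]$. Its *positive half* consists of the elements with $r-|J|$ even, and its *negative half* of the others. Its *value* is the sum of $\delta$ over the positive half minus the sum over the negative half. The value is an iterated finite difference of $P$, so it equals
$$t_1\cdots t_r\,P^{(r+1)}(x)\quad\text{for some }x\in[h/2-1,h].$$

We choose a shape for each $\lambda=0,\dots,\Lambda$. For $\lambda=0$, take $(1,2,\dots,2^{2m-2})$; its value is exactly $Q$. For $\lambda\ge1$, we use the shapes
$$t_l=2^{l-1}c\,\tau^{\epsilon_l},\qquad0\le\epsilon_1\le\dots\le\epsilon_r\le2,\qquad m-1\le r\le2m-1,$$
with integral $\epsilon_l$. Their subset sums are distinct and less than $h/4$. Their values are divisible by $Q$, since $c\mid t_1$. By (4.7), the value has order $\tau^\lambda$, where
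$$\lambda=(2m+1)(2m-1-r)+\sum\epsilon_l.$$
The sum $\sum\epsilon_l$ can be any integer in $[0,2r]$. Hence, the shapes with $r\ge m$ realize all $\lambda<m(2m+1)$, and those with $r=m-1$ realize the remaining $\lambda\le\Lambda$.

For each $\lambda$, choose $L=\lfloor\tau^{3/2}\rfloor$ switches of the corresponding shape, all of them pairwise disjoint. This can be done one switch at a time: there are $h/4\asymp\tau^2$ starting points in $[h/2,3h/4]$, and only $O(L)$ of them are ever forbidden.

List the values in the order of increasing $\lambda$. They are positive multiples of $Q$, and the first $L$ of them equal $Q$. For large $d$, each later value is at most the sum of the preceding ones, because $\tau^\lambda=o(L\tau^{\lambda-1})$. By induction, *every multiple of $Q$ between $0$ and the total value $\Sigma\asymp L\tau^\Lambda$ is the sum of the values of some of the switches.*

*The set $I$.* Start with $0$ and the negative halves of all switches. The deficit in (4.4) is
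$$T=b(d-e)-1-b(e)-O(L\tau^\Lambda)\asymp\tau^{\Lambda+2},\qquad T<b(d).$$
At least $h/(4c)$ multiples of $c$ in $[h/2,h]$ belong to no switch. By the choice of $C$, the sum of $\delta$ over them exceeds $T$. Add them to $I$ one by one. By (4.6), each step lowers the deficit by a number of order $\tau^\Lambda$ that is congruent to $1$ modulo $Q$.

Stop at the last step at which the deficit is a nonnegative multiple of $Q$. Such a step exists, since $T/\tau^\Lambda\to\infty$, and the remaining deficit is $O(\tau^\Lambda)$, hence at most $\Sigma$. It is therefore the sum of the values of some switches. Replacing the negative halves of these switches with their positive halves, we obtain (4.4). ∎

### 4.5. Proof of Theorem 2.1.1: the case $p>d-\ell$

Take $e$, $h$, and $I$ as in Lemma 4.4.1, and put $a=d-e$. These data do not depend on $k$. Since $e\to\infty$ and $e,h=o(d)$, conditions (4.1) and $a\ge2n^2$ hold for $d$ large in terms of $n$ and $\ell$. Furthermore,
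$$\kappa\le n\,b(\ell),\qquad b(e)\asymp\tau^{2m^2+m},\qquad h(a+1)^{m-1}\asymp\tau^{2m^2+m-1},$$
so (4.3) holds as well. Proposition 4.3.1 gives a reduction of level $b(d)-b(a)\ge e\ge\ell$. Together with Section 3.3, this completes the proof. ∎

## 5. Applications

### 5.1. Proof of Theorems 1.2.2 and 1.2.3

The module $A_{n,g}$ has index $g$. For $g<n$, it is free by Lemma 2.3.1, since $e_{12}$ acts nontrivially on $\Lambda^gE$. For $g=n$, it is free because a general pair of matrices generates the algebra $\operatorname{End}E$.

The dimension of $A_{n,g}$ is bounded in terms of $n$, so Theorem 1.2.2 follows from Theorem 2.1.1 and Corollary 2.2.3. Since $\dim A_{n,n}-1=2n^2$, Theorem 1.2.3 follows in the same way from Theorem 2.1.2(2). ∎

### 5.2. Proof of Theorem 1.2.1

In view of Theorems 2.1.1 and 2.1.2(1) and Corollary 2.2.3, it suffices to prove the following lemma.

**Lemma 5.2.1.** *Let $n=4$. For each $g\in\{1,2,4\}$, there is a free module $A_0$ of index $g$ and dimension at most $33$ such that $X_{A_0}$ is rational over $k$.*

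*Proof.* For $g=1$, take $A_0=E^{\oplus4}$. Then $G$ is a dense orbit in $\mathbb P(A_0)$, and $X_{A_0}$ is a point. For $g=4$, take $A_0=A_{4,4}$. The field $k(X_{A_0})=Z_4$ is purely transcendental over $k$ by Formanek's theorem [F].

For $g=2$, take $A_0=\operatorname{Hom}(k^5,\Lambda^2E)$, of dimension $30$. The Pfaffian $\operatorname{pf}$ is a quadratic form on $\Lambda^2E$ with nondegenerate polar form $\langle\,,\rangle$. In every characteristic, the exterior square identifies $G$ with the group $\mathrm{PGO}_6^+$ of proper projective similitudes of $\operatorname{pf}$, see [KMRT, §§15.D, 26.B].

Consider the map $\varphi\mapsto\operatorname{pf}\circ\,\varphi$ from $A_0$ to the $15$-dimensional space of quadratic forms on $k^5$. Its differential sends $\psi$ to the form $z\mapsto\langle\varphi z,\psi z\rangle$, and it is surjective when $\varphi$ is injective. We thus obtain a generically smooth invariant rational map $\mathbb P(A_0)\dashrightarrow\mathbb P^{14}$.

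Pass to $\bar k$. A general $\varphi$ is injective, with image $v^\perp$, where $\operatorname{pf}(v)\ne0$. By Witt's extension theorem [EKM, Theorem 8.3], two injective maps inducing the same form differ by an element of $\mathrm O_6$. The stabilizer of $\varphi$ in $\mathrm O_6$ consists of the identity and the reflection in $v$, which is improper.

This stabilizer is reduced. Indeed, an element of its Lie algebra has the form $z\mapsto\langle z,v\rangle v'$ with $\langle z,v\rangle\langle z,v'\rangle=0$ for all $z$, and this forces $v'=0$.

Hence, $G$ acts freely and transitively on a general fibre over $\mathbb P^{14}$. The module $A_0$ is therefore free, and the induced map $X_{A_0}\dashrightarrow\mathbb P^{14}$ is separable and generically injective, that is, birational. ∎

### 5.3. Proof of Theorem 1.3.1

Let $A=A_{n,g}$. By Section 5.1, $M_{n,d}$ is birational to $X_A\times\mathbb P^N$ with $N=b(d)-\dim A$. Under either hypothesis, $N\ge n^2-1$. It is thus enough to find a purely inseparable parametrization of $X_A\times\mathbb P^{n^2-1}$.

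Let $E^{[g]}$ be the Frobenius twist of $E$, on which a matrix $(\gamma_{ij})$ acts as $(\gamma_{ij}^{\,g})$. It is a module of weight $g$. By Lemma 2.2.1,
$$Y:=\mathbb P(A)\times\mathbb P\bigl((E^{[g]})^{\oplus n}\bigr)\approx\mathbb P(A)\times\mathbb P^{n^2-1},$$
so that $Y/G$ is birational to $X_A\times\mathbb P^{n^2-1}$.

On the other hand, $G(\bar k)$ acts simply transitively on the classes of invertible matrices in the second factor of $Y$. Therefore, a general orbit in $Y(\bar k)$ meets the slice $\mathbb P(A)\times\{[\mathrm{id}]\}$ in exactly one point. The rational map from this slice to $Y/G$ is dominant and generically injective on $\bar k$-points. Hence it is purely inseparable. ∎
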